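\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\td}{\tilde}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
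\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title[The Onsager exponent for continuous irrotational entropy solutions]{On the Onsager exponent for continuous irrotational entropy solutions to the isentropic compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $1/3$ is the exact $L^3$-based regularity threshold for energy conservation in the isentropic compressible Euler equations, even among flows with neither shocks nor vorticity. In every dimension $d\ge2$, for every genuinely nonlinear pressure law and every $\beta<1/3$, we construct H\"older continuous irrotational entropy solutions in $C_tB^\beta_{3,\infty}$ whose local energy dissipation is any prescribed small smooth nonnegative function. They exist arbitrarily close to every smooth irrotational flow, and uncountably many of them share the same initial data.
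\end{abstract}

\maketitle

\section{Introduction}

An isentropic gas on $[0,T]\times\T^d$, where $\T^d=\R^d/\Z^d$ and $d\ge2$, is governed by the Euler equations
\begin{equation}\label{CE}
\begin{cases}
\pa_t\varrho+\div_x(\varrho u)=0,\\
\pa_t(\varrho u)+\div_x(\varrho u\otimes u)+\na_xp(\varrho)=0
\end{cases}
\end{equation}
for its density $\varrho>0$ and velocity $u$. We assume throughout that $p\in C^\infty((0,\infty))$ satisfies
\begin{equation}\label{GNL}
p'>0,\qquad 2p'+\varrho p''\neq0 .
\end{equation}
Thus the system is hyperbolic and its sound waves are genuinely nonlinear, as for every polytropic or isothermal gas. Let $P$ solve $\varrho P'=P+p$. The \emph{dissipation} of a bounded weak solution is the distribution $\cD$ defined by
\begin{equation}\label{LEI}
\pa_t\Big(\frac{\varrho|u|^2}2+P(\varrho)\Big)+\div_x\Big(\Big(\frac{\varrho|u|^2}2+\varrho P'(\varrho)\Big)u\Big)=-\cD,
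\end{equation}
and an \emph{entropy solution} is one with $\cD\ge0$.

Entropy solutions agree with the classical solution while the latter exists \cite{Daf}, but they are not unique in general. This was discovered by De Lellis and Sz\'ekelyhidi \cite{DS10}. It was extended to regular initial densities \cite{Ch}, to Lipschitz data \cite{CDK}, and to dense sets of data, see for instance \cite{BM}. Giri and Kwon \cite{GK} showed that shocks are not the cause: they found non-unique entropy solutions on $\T^3$ with smooth density and $C^{1/7-}$ momentum. Their oscillations are divergence-free, so the irregularity of their solutions lies in the vorticity. None of these constructions keeps the flow irrotational, and Elling \cite{El} conjectured that entropy solutions are unique in the potential flow model. In one dimension, where there is no vorticity, Lorent and Peng \cite{LP} have recently constructed non-unique bounded solutions of the $p$-system that conserve or dissipate energy. Chen, Vasseur and Yu \cite{CVY} obtained non-unique continuous solutions, without an entropy inequality, for a class of one-dimensional systems that excludes the $p$-system.

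We remove shocks and vorticity at the same time. By a \emph{potential flow} we mean a continuous weak solution of \eqref{CE} for which there is $\phi\in C^1([0,T]\times\R^d)$ with
\begin{equation}\label{Bern}
u=\na_x\phi,\qquad \pa_t\phi+\tfrac12|u|^2+P'(\varrho)=0 .
\end{equation}
Such a flow solves both the Euler equations and the potential flow model. Every smooth irrotational solution of \eqref{CE} is an example. We measure regularity in
\[
\cX^{\beta,\gamma}=C^\gamma([0,T]\times\T^d)\cap C([0,T];B^\beta_{3,\infty}(\T^d))\cap B^\beta_{3,\infty}((0,T)\times\T^d).
\]

\begin{thm}\label{thm}
Let $(\bar\varrho,\bar u)$ be a smooth potential flow on $[0,T]\times\T^d$ and let $0<\beta<1/3$. There is $\gamma>0$ such that, for every $\varepsilon_0>0$, uncountably many potential flows $(\varrho,u)$ have the same initial data, satisfy \eqref{LEI} with $\cD=0$, and obey
\begin{equation}\label{close}
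\norm{(\varrho,u)-(\bar\varrho,\bar u)}_{\cX^{\beta,\gamma}}\le\varepsilon_0 .
\end{equation}
\end{thm}

\noindent For a gas near rest these flows are subsonic, so the uniqueness conjectured in \cite{El} fails in this class.

\medskip

Our main result concerns the energy balance. Feireisl, Gwiazda, \'Swierczewska-Gwiazda and Wiedemann \cite{FGSW} proved that a bounded weak solution away from vacuum has $\cD=0$ if $(\varrho,u)\in B^\beta_{3,\infty}((0,T)\times\T^d)$ for some $\beta>1/3$. Shocks show that the exponent cannot be lowered. The question that corresponds to Onsager's conjecture \cite{On} is whether it remains sharp without shocks, when energy has to be lost through a cascade. For incompressible fluids, the conjecture was settled by Isett \cite{Is18}. The local energy inequality was achieved with small H\"older exponents in \cite{Is22,DK}, and in $C_tB^{1/3-}_{3,\infty}$ by Giri, Kwon and Novack \cite{GKN}, following \cite{NV}. For \eqref{CE}, the shock-free dissipative entropy solutions of \cite{GK} have exponent $1/7-$. Mao and Qu \cite{MQ} have reached $C^{1/3-}$, with vorticity and without the entropy inequality. The next theorem gives the sharp exponent together with the entropy inequality, and it does so with sound waves alone.

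\begin{thm}\label{thm.onsager}
Let $(\bar\varrho,\bar u)$, $\beta<1/3$, $\gamma$ and $\varepsilon_0$ be as in Theorem \ref{thm}. There are $K=K(\beta)$ and $\varepsilon_1>0$ such that every $\cD\in C^\infty([0,T]\times\T^d)$ with $\norm{\cD}_{C^{K+1}}\le\varepsilon_1$ is the dissipation of uncountably many potential flows which have the same initial data and satisfy \eqref{close}. In particular, there are continuous irrotational entropy solutions in $\cX^{\beta,\gamma}$ with $\cD>0$ everywhere.
\end{thm}

\begin{rem}
By \cite{FGSW}, Theorem \ref{thm.onsager} is false for $\beta>1/3$. The sharpness is in the $L^3$ scale in which that result is stated. Our exponent $\gamma$ is small, and we do not decide whether dissipative potential flows can belong to $C^{1/3-}$, or to the endpoint space $B^{1/3}_{3,\infty}$. The initial data are produced by the construction and are not smooth.
\end{rem}

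The proof is a convex integration scheme in the sense of \cite{DS13}. The stationary building blocks of the incompressible theory are unavailable, because a sound wave steepens. In Burgers' equation, which describes this steepening, continuous solutions cannot dissipate at all \cite{Daf06}. We therefore use two kinds of waves. Square waves cancel the error at Kolmogorov's rate outside thin layers around their fronts. Bundles of many almost parallel sine waves cancel the error in the layers. The second step needs very high frequencies, but the layers are so thin that these do not affect the $L^3$ estimates.

Several ingredients are adapted from earlier work. The square waves come from weakly nonlinear geometric optics \cite{HK,HMR}. Their interactions are absorbed by phase shifts, as in \cite{OY}, and they are localized by the period doubling of Kohn and M\"uller \cite{KM}. A linear step precedes the oscillatory one, as in \cite{GR,MQ}. It uses transport of wave action \cite{Wh}, Smith's application of the Nullstellensatz \cite{Sm}, and kernels supported in cones as in \cite{OT}. The phases in a bundle are chosen as in \cite{SZ}. Branching of solutions by a change of sign is taken from \cite{Is22,DK,GK}.

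\section{Outline of the proof}

From now on $z=(t,x)$, and $\na$ and $\div$ are taken in space-time. We write covectors as $\xi=(\xi_0,\xi')$, denote the standard basis by $\be_0,\dots,\be_d$, and set $v\wedge w=v\otimes w-w\otimes v$. The divergence of a matrix is taken in its second index, so $\div\Omega$ is divergence-free when $\Omega$ is antisymmetric.

Let $L=L(\psi)$ be smooth on an open set $\mathcal U\subset\R^{1+d}$, and put $J=L'$, $g=L''$, $c=L'''$. The vectors $g\xi$ and $c[\xi,\td\xi]$ are obtained by leaving one argument free. The \emph{flux} of $L$ is the list of $d+2$ vectors
\[
\cF=(J,\Pi_0,\dots,\Pi_d),\qquad \Pi_\nu=\psi_\nu J-L\,\be_\nu .
\]
Operations on vectors are applied to each entry of a flux. For smooth $\phi$ we have $\div\Pi_\nu(\na\phi)=\pa_\nu\phi\,\div J(\na\phi)$. We assume the following at each $\psi\in\mathcal U$.
\begin{itemize}
\item[(H)] The form $g$ has signature $(+,-,\dots,-)$ and $g^{00}>0$. There is a vector $V$ with $g^{-1}(V,V)>0$ such that $c[\xi,\xi,\xi]=(V\cdot\xi)^3$ whenever $\xi$ is \emph{null}, that is, $g(\xi,\xi)=0$.
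\end{itemize}

\begin{thm}\label{thm.L}
Assume \textup{(H)} and $d\ge2$. Let $\bar\phi$ be a smooth solution of $\div J(\na\bar\phi)=0$, with spatially periodic gradient, for $t$ in a neighborhood of $[0,T]$. Let $0<\beta<1/3$. There are $\gamma>0$ and $K=K(\beta)$ such that for every $\varepsilon_0>0$ there is $\varepsilon_1>0$ with the following property. If $f\in C^\infty([0,T]\times\T^d;\R^{d+2})$ and $\norm f_{C^{K+1}}\le\varepsilon_1$, then uncountably many gradients $\psi=\na\phi$, which coincide for $t\le T/2$, satisfy
\[
\div\cF(\psi)=f\ \text{ in }(0,T)\times\T^d,\qquad \norm{\psi-\na\bar\phi}_{\cX^{\beta,\gamma}}\le\varepsilon_0 .
\]
\end{thm}

Fix a compact interval $I$, with $[0,T]$ in its interior, such that $\bar\phi$ is a solution on a neighborhood of $I$. Extend $\na\bar\phi|_I$ to a field $\bar\psi$ on $\R\times\T^d$ with bounded derivatives whose range has a compact neighborhood $\cK\subset\mathcal U$. It need not be a gradient outside $I$. All states below are close to $\bar\psi$, and hence lie in $\cK$. Extend $f$ with compact support and comparable $C^{K+1}$ norm. We may assume $|f|\le1$.

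\begin{defn}
A \emph{relaxed flow} on an interval $I'\subset I$ is a pair $(\psi,E)$ on $\R\times\T^d$ such that $\psi-\bar\psi$ is the gradient of a function on $\R\times\T^d$ and $\div(\cF(\psi)+E)=f$ on $I'\times\T^d$.
\end{defn}

\subsection{Induction scheme}
The size of the error will be uniform in space, but its frequency will not. A \emph{scale} is a function $\ell:\R\times\T^d\to(0,1/100]$ which is bounded away from zero and has Lipschitz constant at most $1/100$. Let $\norm\cdot_0$ be the supremum norm and $[\,\cdot\,]_\gamma$ the H\"older seminorm, and put
\[
\norm F_\ell=\sup_z\norm{F(z+\ell(z)\,\cdot)}_{C^{K,\gamma}(B_1)},\qquad \tn F_\ell=\norm F_\ell+[F]_\gamma .
\]
These norms are nondecreasing in $\ell$. They satisfy the usual product and composition estimates uniformly in $\ell$. The parameters are
\begin{equation}\label{par}
s=3\beta,\quad \ep=\frac{1-s}{40},\quad b=\frac32-3\ep,\quad K=\lceil5/\ep\rceil,\quad a_q=a_0^{(b^q)},\quad I_q=(-2a_q,T+2a_q).
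\end{equation}
Lemma \ref{lem.pos} provides an integer $m$ depending only on the background. We set
\begin{equation}\label{par2}
C_1=20m\lceil60/\ep\rceil,\qquad C_2=\frac{C_1+2}{1-s},\qquad C_3=3(C_1+C_2+2),\qquad\gamma=\frac{\ep}{3C_3}.
\end{equation}
The number $a_0>0$ is chosen last and is sufficiently small. Constants in $\lec$, $\approx$ and $O(\cdot)$ may depend on $L,\bar\phi,T,\beta$ and on the order of a derivative, but never on $q$ or $a_0$. Unless stated otherwise, $O(\cdot)$ is a pointwise bound.

A \emph{tuple of level $q$} consists of a relaxed flow $(\psi_q,E_q)$ on $I_q$ and a scale $\ell_q$ such that
\begin{gather}
\tn{\psi_q-\bar\psi}_{\ell_q}\le a_0^{1/2}-a_q^{1/2},\qquad \tn{E_q}_{\ell_q}\le a_q^{2+\ep},\label{ind1}\\
a_q^{C_3}\le\ell_q\le a_q,\qquad \sup_t\int_{\T^d}\ell_q^{-s}\,dx\le a_q^{-1-s}.\label{ind2}
\end{gather}

\begin{prop}[Inductive proposition]\label{p.ind}
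If $a_0$ is small enough, every tuple of level $q$ has a \emph{successor}, that is, a tuple of level $q+1$ with
\begin{equation}\label{cauchy}
\tn{\psi_{q+1}-\psi_q}_{\ell_{q+1}}\le a_q^{1-2\ep}.
\end{equation}
\end{prop}

\begin{prop}[Bifurcating inductive proposition]\label{p.bif}
Fix a tuple of level $q$ and the successor constructed in Proposition \ref{p.ind}. Suppose that a second tuple of level $q$, possibly the same one, coincides with the first for $t\le t_1$, where $t_1\le3T/4$. Then it has two successors which coincide with the fixed successor for $t\le t_1-a_q$ and satisfy
\[
\sup_{[0,T]\times\T^d}|\psi_{q+1}^+-\psi_{q+1}^-|\ge a_q^{1+\ep}.
\]
\end{prop}

The exponent $1/3$ arises as follows. We cancel an error of size $a_q^2$ by waves of amplitude $a_q$ and wavelength about $a_q\ell_q$, leaving an error of size about $a_q^3$. Away from thin layers we thus have roughly $a_{q+1}=a_q^{3/2}$ and $\ell_{q+1}=a_q\ell_q$, which gives $\ell_{q+1}=a_q^3$.

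\subsection{Construction of a starting tuple}
Take $\psi_0=\bar\psi$ and $\ell_0=a_0$, and let $E_0$ have time component $\int_0^tf\,dt$ and no spatial components. Since $\tn{E_0}_{\ell_0}\lec\varepsilon_1$, this is a tuple of level $0$ once $\varepsilon_1$ is small in terms of $a_0$.

\subsection{Proof of Theorem \ref{thm.L}}
Consider any sequence of successors of the starting tuple, and let $w_q=\psi_{q+1}-\psi_q$. By \eqref{cauchy}, for $y\in\R^{1+d}$,
\[
|w_q(z+y)-w_q(z)|^3\lec a_q^{3-6\ep}\min\Big(1,\frac{|y|}{\ell_{q+1}(z)}\Big)^3\le a_q^{3-6\ep}|y|^s\ell_{q+1}(z)^{-s}.
\]
Since $3-6\ep-b(1+s)\ge54\ep$, it follows from \eqref{ind2} that
\[
\sup_t\norm{w_q(\cdot+y)-w_q}_{L^3(\T^d)}\lec a_q^{18\ep}|y|^\beta .
\]
Together with \eqref{cauchy}, this gives $\norm{w_q}_{\cX^{\beta,\gamma}}\lec a_q^{18\ep}$. Hence $\psi_q$ converges in $\cX^{\beta,\gamma}$ to a gradient $\psi$, which lies within $\varepsilon_0$ of $\na\bar\phi$ if $a_0$ is small. As $E_q\to0$ uniformly, $\div\cF(\psi)=f$.

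Fix one sequence given by Proposition \ref{p.ind} as a reference. Applying Proposition \ref{p.bif} at every level produces a binary tree of tuples, all of which coincide with the reference tuple of their level for $t\le 3T/4-\sum_qa_q$. This includes $t\le T/2$. If two branches separate in passing from level $q$ to level $q+1$, their limits differ somewhere by at least $a_q^{1+\ep}-2\sum_{i>q}a_i^{1-2\ep}$. This number is positive because $b(1-2\ep)>1+\ep$. \qed

\subsection{Proof of Theorems \ref{thm} and \ref{thm.onsager}}
Given a covector $\psi$, define $u=\psi'$ and define $\varrho$ by $P'(\varrho)=-\psi\cdot\be_0-\frac12|u|^2$. This is possible on an open set $\mathcal U$ because $P''=p'/\varrho>0$. Take $L(\psi)=p(\varrho)$. Differentiation gives
\[
J=-(\varrho,\varrho u),\quad \Pi_i=-(\varrho u_i,\varrho u_iu)-p\,\be_i,\quad
\Pi_0=\big(\tfrac12\varrho|u|^2+P,\ (\tfrac12\varrho|u|^2+\varrho P')u\big).
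\]
Moreover $g(\xi,\xi)=\frac{\varrho}{p'}(\xi_0+u\cdot\xi')^2-\varrho|\xi'|^2$, and for null $\xi$,
\[
c[\xi,\xi,\xi]=\frac{\varrho\,(2p'+\varrho p'')}{(p')^3}\,(\xi_0+u\cdot\xi')^3 .
\]
Thus \eqref{GNL} implies (H). For $\psi=\na\phi$, the equation $\div\cF(\psi)=(0,-\cD,0,\dots,0)$ is exactly \eqref{CE} and \eqref{LEI}, while \eqref{Bern} holds by definition. A smooth potential flow extends to a slightly longer time interval by local well-posedness \cite{Daf}. Since $(\varrho,u)$ is a smooth function of $\psi$ and determines it, both theorems follow from Theorem \ref{thm.L}. \qed

\section{Construction of the linear correction}

We now fix a tuple of level $q$ and write $a=a_q$. In this section we replace $E_q$ by the averaged flux of a family of sound waves.

\subsection{Acoustic stresses}
With $C_\nu=J\wedge\be_\nu$, the derivatives of $\Pi_\nu$ are
\begin{equation}\label{dPi}
\begin{gathered}
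\Pi_\nu'[\xi]=\psi_\nu\,g\xi+C_\nu\xi,\qquad \Pi''_\nu[\xi,\td\xi]=\psi_\nu\,c[\xi,\td\xi]+Z_\nu(\xi,\td\xi),\\
Z_\nu(\xi,\td\xi)=\td\xi_\nu\,g\xi+\xi_\nu\,g\td\xi-g(\xi,\td\xi)\be_\nu .
\end{gathered}
\end{equation}
Here and below, the subscript $\nu$ on $\psi$ or $\xi$ denotes a component. We shall use
\begin{equation}\label{ids}
\xi\cdot Z_\nu(\xi,\td\xi)=g(\xi,\xi)\td\xi_\nu,\qquad \div C_\nu=g\na\psi_\nu-(\div J)\be_\nu,
\end{equation}
where the second identity holds when the field $\psi$ is a gradient.

For $\omega\in\mathbb S^{d-1}$ let $\zeta(\psi,\omega)=(\tau,\omega)$ be null, with $\tau$ the larger of the two roots. We call $\omega$ the \emph{direction} of $\zeta$ and of its positive multiples. Put
\[
\cN_\psi=\{R\,\zeta(\psi,\omega)\otimes\zeta(\psi,\omega):R\ge0,\ \omega\in\mathbb S^{d-1}\}.
\]
A polynomial that vanishes on the real null cone is divisible by $g(\xi,\xi)$. Hence $\cN_\psi$ spans the \emph{traceless} symmetric tensors, those with $g:M=0$, and the identity in (H) extends to complex null covectors. Diagonalizing $g$ shows that, uniformly in $\psi\in\cK$,
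\begin{equation}\label{cone}
g(\zeta(\psi,\omega),\zeta(\psi,\td\omega))\approx|\omega-\td\omega|^2,\qquad \dist(\xi\otimes\xi,\cN_\psi)\lec|g(\xi,\xi)| .
\end{equation}
For a symmetric tensor $M$, which we call a \emph{stress}, we write
\[
\cF(\psi,M)=\cF(\psi)+\tfrac12\cF''(\psi)[M].
\]
Given directions $\omega_1,\dots,\omega_m$, put $\zeta_j=\zeta(\psi,\omega_j)$. For $X=(w,e)\in\R^{1+d}\times\R^m$ define
\[
\cA(\psi)X=\cF'(\psi)[w]+\tfrac12\sum_je_j\,\cF''(\psi)[\zeta_j,\zeta_j].
\]

\begin{lem}\label{lem.pos}
There are distinct $\omega_1,\dots,\omega_m$ such that the $\zeta_j\otimes\zeta_j$ span the traceless tensors for every $\psi\in\cK$, and a bounded field $\bar X=(\na\bar\ph,\bar e)$ on $\R\times\T^d$, with bounded derivatives and $\inf\bar e_j>0$, such that $\div\cA(\bar\psi)\bar X=0$ on $I\times\T^d$.
\end{lem}

\begin{proof}
We work on a slightly larger compact interval, with $g=g(\bar\psi(z))$. Transport a nonnegative bump function $\mathfrak n(z,\xi)$ from $t=0$ along the flow of the Hamiltonian $\frac12g(\xi,\xi)$ on the sheet of the null cone generated by the $\zeta$. Along this flow $|\xi'|$ changes by a bounded factor. We can therefore arrange that $\mathfrak n$ is compactly supported away from $\xi=0$ and is positive wherever $|\xi'|=1$. Set
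\[
\bar M=\int\xi\otimes\xi\ \mathfrak n\,\delta(g(\xi,\xi))\,d\xi=\int_{\mathbb S^{d-1}}n(z,\omega)\,\zeta\otimes\zeta\,d\omega ,
\]
where $n$ is smooth and positive. By Liouville's theorem, the measure $\mathfrak n\,\delta(g(\xi,\xi))\,d\xi\,dz$ is invariant. Testing the invariance with $\xi_\nu$ gives
\begin{equation}\label{vlasov}
\div(g\bar M\be_\nu)+\tfrac12\pa_\nu g:\bar M=0 .
\end{equation}
Let $\bar\ph$ be a periodic solution of the linear wave equation $\div S=0$, where $S=g\na\bar\ph+\frac12c[\bar M]$. The $J$-entry of $\cF'[\na\bar\ph]+\frac12\cF''[\bar M]$ is $S$, and its $\Pi_\nu$-entry is $\bar\psi_\nu S+C_\nu\na\bar\ph+g\bar M\be_\nu$. By \eqref{ids}, the divergence of the latter is
\[
\na\bar\psi_\nu\cdot S-g(\na\bar\psi_\nu,\na\bar\ph)+\div(g\bar M\be_\nu),
\]
which vanishes by \eqref{vlasov}, since $\na\bar\psi_\nu=\pa_\nu\bar\psi$.

Partition the sphere into small pieces of areas $\mathfrak a_j>0$ containing points $\omega_j$. As the partition is refined, the operator $M\mapsto\sum_j\mathfrak a_j(M:\zeta_j\otimes\zeta_j)\,\zeta_j\otimes\zeta_j$ converges, uniformly on $\cK$, to an operator that is invertible on traceless tensors. Hence every traceless $M$ equals $\sum_j\mathfrak a_j\Gamma_j\,\zeta_j\otimes\zeta_j$, where $\Gamma_j(\psi,M)$ is smooth and $|\Gamma_j|\le C|M|$ uniformly over fine partitions. Apply this to the error in the Riemann sum for $\bar M$. For a fine partition we obtain $\bar M=\sum_j\bar e_j\zeta_j\otimes\zeta_j$ with $\bar e_j>0$. Outside $I$, cut off $\bar\ph$ and interpolate $\bar e_j$ to $1$.
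\end{proof}

\subsection{A causal right inverse}
We call a linear operator \emph{causal} if, for every $t_1$, it preserves the property of vanishing for $t\le t_1$.

\begin{lem}\label{lem.inv}
There are $r_0>0$ and a causal linear operator $\cR$, taking fluxes $H$ on $\R\times\T^d$ to fields $(\na\ph,e)$, such that
\[
\div\cA(\bar\psi)\cR H=\div H\ \text{ on }I\times\T^d,\qquad \tn{\cR H}_\ell\lec\tn H_\ell\ \text{ for every scale }\ell\le r_0 .
\]
\end{lem}

\begin{proof}
\emph{Step 1: constant coefficients.} Fix $\psi\in\cK$. Let $\mathbf P(k)$ be the symbol of the operator $(\ph,e)\mapsto\div\cA(\psi)(\na\ph,e)$, obtained by replacing $\na$ with $k$. With $M=\sum e_j\zeta_j\otimes\zeta_j$, the entries of $\mathbf P(k)(\ph,e)$ are
\[
S=g(k,k)\ph+\tfrac12k\cdot c[M]\qquad\text{and}\qquad \psi_\nu S+(Mgk)_\nu .
\]
Let $k\neq0$ be complex. The map $M\mapsto Mgk$ from traceless tensors to $\mathbb C^{1+d}$ is onto. Indeed, if $v$ annihilates its range, then $v\otimes gk+gk\otimes v$ is a multiple of $g$. Its rank is at most $2<1+d$, so it vanishes, and $v=0$. Next, $S$ can be changed without changing $Mgk$. If $g(k,k)\ne0$ we use $\ph$. If $g(k,k)=0$ and $V\cdot k\ne0$ we use $M=k\otimes k$ and (H).

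Choose linear coordinates $(y_0,y')$ in which $g(k,k)=k_0^2-k'\cdot k'$, the vector $V$ is a multiple of $\pa_{y_0}$, and $\pa_{y_0}t>0$. We have shown that the common complex zeros of the maximal minors of $\mathbf P$ satisfy $k_0=k'\cdot k'=0$. The Nullstellensatz and Cramer's rule give $l\ge1$ and real polynomial matrices with
\[
\mathbf P\mathbf Q_1=k_0^{2l}\,\mathrm{Id},\qquad \mathbf P\mathbf Q_2=(k'\cdot k')^l\,\mathrm{Id}.
\]
Taking homogeneous parts, we may assume that the row of $\mathbf Q_i$ corresponding to $\ph$ has degree $2l-2$ and the other rows have degree $2l-1$. With the kernels of Lemma \ref{lem.ker}, set
\[
(\ph,e)=\big(\mathbf Q_1(\na)A_1+\mathbf Q_2(\na)A_2\big)*\div H
\]
for compactly supported $H$ on $\R^{1+d}$. Then $\div\cA(\psi)(\na\ph,e)=\div H$. The kernel of $H\mapsto(\na\ph,e)$ is homogeneous of degree $-1-d$ and smooth away from the origin. All the kernels are supported in $\{|y'|\le y_0\}\subset\{|x|\le Ct\}$, with $C$ uniform over $\cK$.

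\emph{Step 2: variable coefficients.} Use the equivalent norm $\norm H_*=\norm H_\ell+r_0^\gamma[H]_\gamma$. Let $\{\chi_i\}$ be a finite standard partition of unity on a neighborhood of $I\times\T^d$, subordinate to boundedly overlapping balls $B(z_i,r_0)$, $z_i=(t_i,x_i)$. Apply Step 1 to $\chi_iH$ at a state $\psi^i$ to be chosen. Multiply the resulting $(\ph,e)$ by a cutoff in $(t-t_i)/r_0$ which equals $1$ for $t\le t_i+2r_0$ and $0$ for $t\ge t_i+3r_0$. We obtain $X_i=(\na\ph_i,e^i)$, supported in $B(z_i,Cr_0)$, with
\[
\div\cA(\psi^i)X_i=\div(\chi_iH)+S_i .
\]
Here $S_i$ is supported in $t_i+2r_0\le t\le t_i+3r_0$. This set is at distance at least $r_0$ from the support of $\chi_i$, so every derivative of $S_i$ is bounded by $C(r_0)\norm H_0$. By Lemma \ref{lem.CZ}, $\norm{X_i}_*\le C(\psi^i)\norm H_*$, with a constant independent of $r_0$ and $\ell$. Put
\[
\cR_0H=\sum_iX_i,\qquad \cE_1H=\sum_i(\cA(\bar\psi)-\cA(\psi^i))X_i,\qquad \cE_2H=\be_0\int_{-\infty}^t\sum_iS_i\,dt .
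\]
Then $\div\cA(\bar\psi)\cR_0H=\div(1+\cE_1+\cE_2)H$ on $I\times\T^d$, and
\[
\norm{\cE_1H}_*\lec\max_iC(\psi^i)\big(|\bar\psi(z_i)-\psi^i|+r_0\big)\norm H_* .
\]
Cover $\cK$ by finitely many balls, each centered at a state $\psi$ with radius a small multiple of $1/C(\psi)$. Take the $\psi^i$ among their centers, and then take $r_0$ small. This makes the norm of $\cE_1$ at most $1/2$. The operator $(1+\cE_1)^{-1}\cE_2$ is nilpotent, because it delays supports by at least $r_0$ and $\cE_2$ only reads its argument on a bounded time interval. Hence $1+\cE_1+\cE_2$ has a bounded causal inverse, and we set $\cR=\cR_0(1+\cE_1+\cE_2)^{-1}$.
\end{proof}

\subsection{Choice of the weights}\label{ss.lin}
By \eqref{ind1}, $\tn{\cA(\psi_q)-\cA(\bar\psi)}_{\ell_q}\lec a_0^{1/2}$. The equation
\begin{equation}\label{fix}
X=a^2\bar X+\cR\big(E_q-(\cA(\psi_q)-\cA(\bar\psi))X\big)
\end{equation}
can therefore be solved by iteration. Its solution $X=(\na\ph^{(0)},e)$ satisfies $\tn{X-a^2\bar X}_{\ell_q}\lec(a^\ep+a_0^{1/2})a^2$. In particular, $\tn X_{\ell_q}\lec a^2$ and $e_j\approx a^2$. Also $\div\cA(\psi_q)X=\div E_q$ on $I\times\T^d$. Define
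\[
\psi^*=\psi_q+\na\ph^{(0)},\qquad F^*=\cF(\psi_q)+\cA(\psi_q)X .
\]
Then
\begin{equation}\label{Fstar}
\div F^*=f\ \text{ on }I_q\times\T^d,\qquad \norm{F^*-\cF(\psi^*)}_{\ell_q}\lec a^2 .
\end{equation}

\subsection{Partition of unity and regularization}\label{ss.reg}
By a \emph{cube} we mean a dyadic cube in the coordinates $(t+x_1,x)$. These respect spatial periodicity, and none of their faces is parallel to a time slice. The \emph{tiling} of a scale $\ell$ consists of the maximal cubes $Q$ with $\operatorname{diam}Q\le\inf_Q\ell$. On $2Q$ we have $\ell\approx\operatorname{diam}Q$, so each $2Q$ meets boundedly many others. There are thus $\chi_Q\in C_c^\infty(2Q)$ with $\sum_Q\chi_Q^2=1$ and $|\na^k\chi_Q|\lec\ell^{-k}$.

Take the tiling of $\td\ell=a^\ep\ell_q$, and write $\psi^*=\bar\psi+\na\ph^*$. Let $\ph_Q$ and $e_Q$ be the Taylor polynomials of $\ph^*$ and $e$ at the center of $Q$, of degrees $K+1$ and $K$. Set
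\[
\td\psi=\bar\psi+\na\sum_Q\chi_Q^2\ph_Q,\qquad \td e=\sum_Q\chi_Q^2e_Q,\qquad \td M=\sum_j\td e_j\,\zeta_j(\td\psi)\otimes\zeta_j(\td\psi).
\]
Since $a^{\ep K}\le a^5$, Taylor's theorem gives $|\na^k(\ph^*-\ph_Q)|\lec a^5\td\ell^{1-k}$ on $2Q$ for $k\le K+1$. Differences of neighboring polynomials obey this bound for all $k$. The analogous statements hold for $a^{-2}e$. Hence $\td e_j\approx a^2$ and
\begin{equation}\label{reg1}
|\td\psi-\psi^*|+\td\ell\,|\na(\td\psi-\psi^*)|+|\td e-e|\lec a^5,\qquad
\td\ell^k|\na^k(\td\psi,a^{-2}\td e)|\lec a^\ep\quad(k\ge1).
\end{equation}
Using $|X|\lec a^2$, \eqref{Fstar} and $\td\ell\,|f|\le a$, we deduce
\begin{equation}\label{reg2}
F^*=\cF(\td\psi,\td M)+O(a^4),\qquad\quad \td\ell\,|\div J(\td\psi)|\lec a\ \text{ on }I_q\times\T^d .
\end{equation}

\section{Construction of the square wave correction}\label{s.square}

Let $\sigma$ be the power of two in $(a^{C_2}/2,a^{C_2}]$, and set
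\[
\la=a^{-1-\ep},\qquad \delta=\frac1{a\la}=a^\ep,\qquad h=\frac{\sigma\td\ell}\la .
\]
The waves of this section have wavelength $\td\ell/\la$ and fronts of thickness $h$. In the next statement, $r$ plays the role of the distance to the fronts.

\begin{prop}\label{p.A}
There are a smooth function $\ph^{(1)}$, a smooth divergence-free flux $G^{(1)}$, smooth stresses $M_1,\dots,M_{2m}$, and a function $0\le r\lec\td\ell/\la$ with Lipschitz constant $O(1)$, all on $\R\times\T^d$, such that:
\begin{enumerate}[\upshape(i)]
\item $\cF(\td\psi,\td M)+G^{(1)}=\cF\big(\td\psi+\na\ph^{(1)},\sum_iM_i\big)+O(a^3)$ for $-a\le t\le T+a$;
\item $|\na\ph^{(1)}|\lec a$, $M_i\in\cN_{\td\psi}$, and $|M_i|\lec a^2h/(r+h)$;
\item $|\na^k(\na\ph^{(1)},G^{(1)},M_i)|\lec(r+h)^{-k}$ for $k\ge0$;
\item for every $t$ and $0<\tau\le1/2$,
\[
\int_{\{x:\ r\le\tau\td\ell/\la\}}\td\ell^{-s}\,dx\lec\tau|\log\tau|\int_{\T^d}\td\ell^{-s}\,dx .
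\]
\end{enumerate}
\end{prop}

The proof occupies this section. We work in one cube $Q$ of the tiling of $\td\ell$, rescaled so that its side $\ell_Q$ becomes $1$. Potentials are rescaled so that gradients and fluxes keep their values. We write $\psi$ for $\td\psi$ and evaluate $g$, $c$, $\cF'$, $\cF''$ at $\psi(z)$.

\subsection{Phases}
By \eqref{reg1}, $\psi$ is within $O(a^\ep)$ of a constant in every $C^k$ norm on any fixed dilate of $Q$. The method of characteristics gives solutions $\Phi_j$ of the eikonal equation, equal to $\omega_j\cdot x$ on the time slice through the center of $Q$, such that
\[
\xi_j=\na\Phi_j\ \text{ is null},\qquad \xi_j=\zeta_j(\psi)+O(a^\ep)\ \text{ in every }C^k(Q).
\]
The tensors $\xi_j\otimes\xi_j$ still span the traceless tensors. Expanding the small traceless tensor $\td M-\sum\td e_j\xi_j\otimes\xi_j$ in them by least squares, we get
\[
\td M=a^2\sum_j\mathsf e_j\,\xi_j\otimes\xi_j,\qquad \mathsf e_j\approx1,\qquad|\na^k\mathsf e_j|\lec1 .
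\]
Define, for $i\ne j$,
\[
\cL_j=\frac2{c[\xi_j,\xi_j,\xi_j]}\big(2\,g\xi_j\cdot\na_z+\div(g\xi_j)\big),\qquad
\mu_{ji}=-\frac{c[\xi_j,\xi_j,\xi_i]}{2g(\xi_i,\xi_j)} .
\]
The denominators are bounded away from zero by (H) and \eqref{cone}.

\subsection{Profiles}
Let $\rho\approx\dist(\cdot,\pa Q)$ be smooth inside $Q$, with $|\na^k\rho|\lec\rho^{1-k}$ and $\rho\ge1$ on $\frac12Q$. Put $U_0=\{\rho>0.45\}$ and $U_l=\{0.45<2^l\rho<1.2\}$ for $l\ge1$. Choose a smooth $\alpha:(0,\infty)\to[\frac14,\frac12]$ equal to $\frac14$ on $(0,0.6]$ and to $\frac12$ on $[0.9,\infty)$, and write $\alpha_l=\alpha(2^l\rho)$.

For $z\in U_l$, let $\mathsf s(z,\theta)$ be the odd, $2^{-l}$-periodic function of $\theta$ with
\[
\mathsf s=1\ \text{ for }0<2^l\theta<\alpha_l,\qquad \mathsf s=-1\ \text{ for }\alpha_l<2^l\theta<\tfrac12 .
\]
Its jumps lie in $\Sigma(z)=2^{-l}(\{0,\frac12,\pm\alpha_l\}+\Z)$. On $U_l\cap U_{l+1}$ we have $\alpha_l=\frac14$ and $\alpha_{l+1}=\frac12$, so the two definitions of $\mathsf s$ and of $\Sigma$ agree. Thus $\mathsf s$ is a square wave whose period is halved repeatedly towards $\pa Q$. The function $\mathsf d(z,\theta)=\dist(\theta,\Sigma(z))$ has Lipschitz constant $O(1)$, and $\mathsf d\le\rho$. We denote the primitive with zero mean by $\pa_\theta^{-1}$.

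\begin{lem}\label{lem.prof}
For each $j$ there are smooth functions $\Psi(z,\theta)$ and $R(z,\theta)\ge0$, both $1$-periodic in $\theta$, such that $\Psi$ has zero mean in $\theta$ and, with $W=\pa_\theta\Psi$ and $\Xi=\pa_\theta^{-1}\Psi$:
\begin{enumerate}[\upshape(a)]
\item $W^2+R+\delta\cL_j\Psi=\mathsf e_j+O(a)$;
\item $\Psi=0$ and $R=\mathsf e_j$ where $\rho\le\sigma$;
\item $R\lec\sigma/(\mathsf d+\sigma)$, and $W=\mathsf s\sqrt{\mathsf e_j}+O(\delta)$ where $\mathsf d>\sigma$;
\item each $U\in\{\Psi,\na_z\Psi,W,R,\Xi,\na_z\Xi,\na_z^2\Xi\}$ satisfies $|\na_{z,\theta}^kU|\lec(\mathsf d+\sigma)^{-k}$ for $k\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider functions on $U_l\times\R$ that are $2^{-l}$-periodic and even or odd in $\theta$. Say that such a function has \emph{size} $A$ if, in the variables $(\hat z,\hat\theta)=2^l(z,\theta)$, it agrees on $\{0<\hat\theta<\alpha_l\}$ and on $\{\alpha_l<\hat\theta<\frac12\}$ with two functions that are smooth for all $0\le\hat\theta\le\frac12$ and whose derivatives of each order $k\ge0$ are $O(A)$. The derivatives of $\alpha_l$ in $\hat z$ are $O(1)$. Hence $\pa_\theta^{-1}$ takes a function of size $A$ and zero mean to a continuous function of size $2^{-l}A$. For a continuous function of size $A$, the weak derivative $\na_z$ is computed piecewise and has size $2^lA$.

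Starting from $\Psi^0=0$, define
\[
W^{i+1}=\mathsf s\sqrt{\mathsf e_j-\delta\cL_j\Psi^i},\qquad \Psi^{i+1}=\pa_\theta^{-1}W^{i+1}.
\]
By induction, $W^i$ is odd and has size $1$, and $\Psi^i$ is even and has size $2^{-l}$, on every $U_l$. Moreover $W^{i+1}-W^i$ has size $\delta^i$. Take $i=\lceil1/\ep\rceil$. Then
\[
(W^{i})^2+\delta\cL_j\Psi^{i}-\mathsf e_j=\delta\cL_j(\Psi^{i}-\Psi^{i-1})=O(\delta^i)=O(a).
\]
Let $\eta$ be the convolution of $\mathbf 1_{[-1/2,1/2]}$ with a nonnegative mollifier supported in $[-\frac12,\frac12]$, and let $\eta_\sigma=\sigma^{-1}\eta(\cdot/\sigma)$. With convolution in $\theta$ only, put
\[
\Psi=\eta_\sigma*\Psi^i,\qquad R=\eta_\sigma*(W^i)^2-(\eta_\sigma*W^i)^2\ge0 .
\]
Convolution commutes with $\cL_j$, which gives (a). Where $\rho\le\sigma$, the iterates are $\sigma$-periodic, so convolution replaces them by their means. The means of $\Psi^i$ and $W^i$ vanish, and that of $(W^i)^2=\mathsf e_j-\delta\cL_j\Psi^{i-1}$ is $\mathsf e_j$. This proves (b), and also (c) and (d) for $\rho<\sigma$.

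Apart from the term $W^2$ in $R$, each function in (d) is the convolution of $\eta_\sigma$ with a function of size $1$. Where $\mathsf d>\sigma$, the convolution sees a single smooth piece. Its derivatives of order $k$ are then $O(2^{lk})=O(\mathsf d^{-k})$. Also $R\lec(2^l\sigma)^2$ there, and $W=\mathsf s\sqrt{\mathsf e_j}+O(\delta)$. Where $\mathsf d\le\sigma\le\rho$, the convolution is a sum of boundedly many integrals of smooth pieces against $\eta_\sigma$, between endpoints whose derivatives of order $k$ are $O(\rho^{1-k})$. Each derivative then costs at most $\sigma^{-1}$. This proves (c) and (d).
\end{proof}

\subsection{The correction and its flux}
Denote the functions of Lemma \ref{lem.prof} by $\Psi_j,W_j,R_j$. Define $\theta_j(z)$ and $\ph_j(z)$ by
\begin{equation}\label{theta}
\theta_j=\la\Big(\Phi_j+\sum_{i\ne j}\mu_{ji}\ph_i\Big),\qquad \ph_j=\frac a\la\Psi_j(z,\theta_j),\qquad\ph^{(1)}=\sum_j\ph_j .
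\end{equation}
For each $z$ this is a contraction in $(\theta_j)$ with constant $O(a)$, so it has a unique solution, which is smooth in $z$. Below, profiles and their partial derivatives are evaluated at $(z,\theta_j(z))$, and $w_j=aW_j$. Differentiating \eqref{theta} gives the linear system
\begin{equation}\label{sys}
\frac{\na\theta_j}\la=\xi_j+\sum_{i\ne j}(\mu_{ji}\na\ph_i+\ph_i\na\mu_{ji}),\qquad \na\ph_j=w_j\frac{\na\theta_j}\la+\frac a\la\na_z\Psi_j .
\end{equation}
Since $a/\la\le a^2$, it follows that $\ph_j=O(a^2)$, $\na\theta_j/\la=\xi_j+O(a)$, and
\begin{equation}\label{grad}
\na\ph_j=w_j\xi_j+\sum_{i\ne j}\mu_{ji}w_iw_j\,\xi_i+\frac a\la\na_z\Psi_j+O(a^3).
\end{equation}
By Taylor's formula and Lemma \ref{lem.prof}(a),
\begin{multline}\label{Delta}
\cF\Big(\psi+\na\ph^{(1)},a^2\sum_jR_j\,\xi_j\otimes\xi_j\Big)-\cF(\psi,\td M)\\
=\sum_j\Big(\cF'[\na\ph_j]-\frac a{2\la}(\cL_j\Psi_j)\,\cF''[\xi_j,\xi_j]\Big)+\sum_{i<j}w_iw_j\,\cF''[\xi_i,\xi_j]+O(a^3).
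\end{multline}
We now show that the right side is divergence-free up to $O(a^3)$. For this estimate we assume that $Q$ meets $\{-a\le t\le T+a\}$, so that $\psi$ is a gradient and $\div J=O(a)$ by \eqref{reg2}. The formulas for the potentials make sense in every cube.

Put $n_j=\xi_j/|\xi_j|^2$ and $B_j=g\xi_j\wedge n_j$. Since $\xi_j$ is a null gradient, for every covector $\xi$ we have
\begin{equation}\label{B}
\begin{gathered}
(g-B_j)\xi_j=0,\qquad \xi_j\cdot(g-B_j)\xi=2g(\xi_j,\xi),\\
\xi_j\cdot(g+B_j)\xi=0,\qquad \xi_j\cdot\div B_j=-\div(g\xi_j).
\end{gathered}
\end{equation}
From the $J$-entry and the $\Pi_\nu$-entry of \eqref{Delta} subtract, respectively,
\begin{equation}\label{pot1}
\div\sum_j\ph_jB_j\qquad\text{and}\qquad\div\sum_j\ph_j(\psi_\nu B_j+C_\nu).
\end{equation}
By \eqref{dPi}, \eqref{ids}, \eqref{grad} and the first identity in \eqref{B}, what remains is, up to $O(a^3)$,
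\begin{equation}\label{rest}
\sum_jY_j+\sum_{i<j}w_iw_jY_{ij}\quad\text{and}\quad
\sum_j(\psi_\nu Y_j+Y_j^\nu)+\sum_{i<j}w_iw_j\big(\psi_\nu Y_{ij}+Z_\nu(\xi_i,\xi_j)\big),
\end{equation}
where
\begin{align*}
Y_j&=\frac a\la\Big((g-B_j)\na_z\Psi_j-\Psi_j\div B_j-\tfrac12(\cL_j\Psi_j)\,c[\xi_j,\xi_j]\Big),\\
Y_j^\nu&=-\frac a\la\Big(\Psi_j(g+B_j)\na\psi_\nu+\tfrac12(\cL_j\Psi_j)\,Z_\nu(\xi_j,\xi_j)\Big),\\
Y_{ij}&=\mu_{ji}(g-B_j)\xi_i+\mu_{ij}(g-B_i)\xi_j+c[\xi_i,\xi_j].
\end{align*}
By \eqref{B}, the definition of $\cL_j$ gives $\xi_j\cdot Y_j=0$, and that of $\mu_{ji}$ gives $\xi_i\cdot Y_{ij}=\xi_j\cdot Y_{ij}=0$. By \eqref{B} and \eqref{ids}, $\xi_j\cdot Y_j^\nu=0$, and $Z_\nu(\xi_i,\xi_j)$ is annihilated by $\xi_i$ and $\xi_j$. Every term in \eqref{rest} is therefore of one of two types.

\emph{Self-interactions} have the form $Y(z,\theta_j)$, where $\xi_j\cdot Y=0$ and $Y$ is $a/\la$ times a linear combination of $\Psi_j$ and $\na_z\Psi_j$ with smooth coefficients depending only on $z$. Such a $Y$ has zero mean in $\theta$, and $\na_z\pa_\theta^{-1}Y=O(a/\la)$ by Lemma \ref{lem.prof}(d). Hence
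\begin{equation}\label{pot2}
\div\big(\la^{-1}(\pa_\theta^{-1}Y)(z,\theta_j)\wedge n_j\big)=(Y\wedge n_j)\frac{\na\theta_j}\la+O(a^3)=Y+O(a^3).
\end{equation}

\emph{Cross interactions} have the form $w_iw_jY(z)$ with $\xi_i\cdot Y=\xi_j\cdot Y=0$. Take smooth vectors $n,n'$ dual to $\xi_i,\xi_j$. Let $\mathsf H$ be the alternating sum of the six permutations of $Y\otimes n\otimes n'$, so that $\mathsf H[\,\cdot\,,\xi_i,\xi_j]=Y$. The matrix $\ph_i\mathsf H[\,\cdot\,,\cdot\,,\na\ph_j]$ is antisymmetric. Second derivatives of $\ph_j$ cancel in its divergence, and so
\begin{equation}\label{pot3}
\div\big(\ph_i\mathsf H[\,\cdot\,,\cdot\,,\na\ph_j]\big)=\mathsf H[\,\cdot\,,\na\ph_i,\na\ph_j]+O(|\ph_i||\na\ph_j|)=w_iw_jY+O(a^3).
\end{equation}

Let $G^{(1)}$ be the sum of the divergences in \eqref{pot1}, \eqref{pot2} and \eqref{pot3}. It is divergence-free and equals \eqref{Delta} up to $O(a^3)$. Both $G^{(1)}$ and $\ph^{(1)}$ vanish where $\rho<\sigma$. Let $0\le\vartheta\le1$ be a smooth function of $\rho/\sigma$, equal to $0$ for $\rho\le\sigma/2$ and to $1$ for $\rho\ge\sigma$. Set
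\[
M_j=\vartheta\,a^2R_j\,\xi_j\otimes\xi_j,\qquad M_{m+j}=(1-\vartheta)\,\td e_j\,\zeta_j\otimes\zeta_j\qquad(1\le j\le m).
\]
By Lemma \ref{lem.prof}(b), these stresses add up to $a^2\sum_jR_j\xi_j\otimes\xi_j$. All these fields join smoothly across the faces of the cubes. This proves (i).

\subsection{Estimates on the correction}
Put $r_Q(z)=\min_j\mathsf d(z,\theta_j(z))$. This function has Lipschitz constant $O(\la)$ and vanishes on $\pa Q$. In the original variables, we define $r=\ell_Qr_Q/\la$ on $Q$. Then $r\lec\td\ell/\la$, and $r$ has Lipschitz constant $O(1)$. Statement (ii) follows from \eqref{grad}, Lemma \ref{lem.prof}(c) and $r_Q\le\rho$.

By \eqref{sys} and the formulas above, the fields $\na\theta_j/\la$, $\na\ph^{(1)}$, $G^{(1)}$ and $R_j\xi_j\otimes\xi_j$ are smooth bounded functions, with bounded derivatives, of $z$ and of the quantities $U(z,\theta_j(z))$ from Lemma \ref{lem.prof}(d). The chain rule and induction on $k$ bound their derivatives of order $k$ by $(\la/(r_Q+\sigma))^k$. The derivatives of $\vartheta$ obey the same bound, as they are supported where $r_Q\le\sigma$. Scaling back gives (iii).

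For (iv), we claim that on every time slice of the rescaled cube
\begin{equation}\label{meas}
|\{x:r_Q\le\tau\}|\lec\tau|\log\tau|\qquad(0<\tau\le\tfrac12).
\end{equation}
The faces of $Q$ are transversal to the slice. Hence $\{\rho\le\tau\}$ has measure $O(\tau)$. For $2^{-l}\ge\tau$, the set $\{2^{-l-1}\le\rho\le2^{-l}\}$, or $\{\rho\ge\frac12\}$ if $l=0$, is covered in the slice by $O(2^{l(d-1)})$ balls contained in $U_l$ of radius comparable to $2^{-l}$. Consider a segment with direction $\omega_j$ in one of these balls. Along it, each of the functions $\theta_j$, $\theta_j-2^{-l-1}$ and $\theta_j\pm2^{-l}\alpha_l$ increases at a rate comparable to $\la$. It comes within $\tau$ of $O(\la)$ points of $2^{-l}\Z$, each time on a set of length $O(\tau/\la)$. Each ball thus contributes $O(\tau2^{-l(d-1)})$ to \eqref{meas}, and summing proves the claim.

If $Q$ meets a time slice, then in the original variables $2Q$ meets it in a set of measure comparable to $\ell_Q^d$. By bounded overlap, $\sum\ell_Q^{d-s}\lec\int\td\ell^{-s}dx$, where the sum is over those cubes. Summing \eqref{meas} gives (iv) and completes the proof of Proposition \ref{p.A}. \qed

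\section{Construction of the layer correction}\label{s.layer}

In the fronts, the stresses $M_i$ are still of size $a^2$. To reduce them, we distribute the energy of one wave among
\[
N=\lceil a^{-\ep/20}\rceil\ \text{ waves, separated by angles of order }\ \Theta=a^{1/2-\ep/4}.
\]
Distinct waves do not resonate because $\Theta^2\gg a$. Each wave resonates with itself, but the resulting $N$ second harmonics largely cancel. The angles are small enough that the remaining stress stays close to $\cN_\psi$, so the step can be repeated.

\begin{lem}\label{lem.B}
Let $h'$ be a scale. Let $\psi$, with $|\psi-\bar\psi|\lec a_0^{1/2}$, and $M$ satisfy
\[
|\na\psi|+|\na M|\lec1/h',\qquad|M|\lec a^2,\qquad\dist(M,\cN_\psi)\lec a^{3-\ep}.
\]
Then there are smooth $\ph$, $G$, $M'$, supported in $\{|M|\ge\frac12a^{3-2\ep}\}$, such that $\div G=0$ and
\begin{gather}
\cF(\psi,M)+G=\cF(\psi+\na\ph,M')+O(a^{3-2\ep}),\label{B1}\\
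\norm{M'}_0\lec N^{-1/3}\norm M_0+a^{3-\ep},\qquad \dist(M',\cN_\psi)\lec a^{3-\ep},\label{B2}\\
|\na\ph|\le a^{1-\ep},\qquad|\na^k(\na\ph,G,M')|\lec(a^{10}h')^{-k}\quad(k\ge0).\label{B3}
\end{gather}
The constants depend on those in the hypotheses, but not on $h'$.
\end{lem}

\begin{proof}
\emph{Step 1: the bundles.} Take the tiling of $a^5h'$ with its cutoffs $\chi_Q$ and centers $z_Q$. Set $\Lambda_Q=1/(a^{10}h'(z_Q))$ and $\psi_Q=\psi(z_Q)$. On $2Q$, the fields $\psi$ and $M$ vary by $O(a^5)$, and $|\na\chi_Q|\lec a^5\Lambda_Q$. We keep only the cubes with $|M(z_Q)|\ge a^{3-2\ep}$. For each of them, choose $R_Q>0$ and $\xi_Q=\zeta(\psi_Q,\omega_Q)$ with
\begin{equation}\label{RQ}
M=R_Q\,\xi_Q\otimes\xi_Q+O(a^{3-\ep})\quad\text{on }2Q .
\end{equation}
Since $d\ge2$, there are uniformly bounded covectors $\xi_Q^\perp,\xi_Q^*$ such that, for $g=g(\psi_Q)$, the covector $\xi_Q^*$ is null, $g(\xi_Q,\xi_Q^*)=\frac12$, $g(\xi_Q^\perp,\xi_Q^\perp)=-1$, and $\xi_Q^\perp$ is $g$-orthogonal to $\xi_Q$ and $\xi_Q^*$. The curve $\xi_Q(v)=\xi_Q+v\xi_Q^\perp+v^2\xi_Q^*$ satisfies
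\[
g(\xi_Q(v),\xi_Q(v'))=\tfrac12(v-v')^2 .
\]
In particular it is null, and by \eqref{cone} its direction is a bi-Lipschitz function of $v\in[0,1]$. The bundle of $Q$ is
\[
\xi_{Q,j}=\xi_Q(\Theta(j_Q+j)),\qquad1\le j\le N .
\]
Choose the integers $0\le j_Q\lec N$ one at a time, so that the directions in two different bundles are at distance at least $\Theta$ whenever the doubled cubes meet. This is possible because each of the boundedly many neighboring bundles excludes $O(N)$ values of $j_Q$.

Let $\varsigma_j$ be the signs of Lemma \ref{lem.sign}, and take $\upsilon_j\in\{0,\pi/2\}$ with $e^{2i\upsilon_j}=\varsigma_j$. For an index $\iota=(Q,j)$, define in a chart around $Q$
\[
k_\iota=\Lambda_Q\xi_\iota,\qquad\theta_\iota=k_\iota\cdot z+\upsilon_j,\qquad A_\iota=\chi_Q\big(2(1-N^{-1/3})R_Q/N\big)^{1/2}.
\]
Put $\bar R=\sum_Q\chi_Q^2R_Q$, so that $\bar R\lec|M|$. At each point, $O(N)$ of the $A_\iota$ are nonzero, and $A_\iota^2\lec\bar R/N$. Since $k_{Q,j}\cdot z$ is a quadratic polynomial in $j$, Lemma \ref{lem.sign} gives
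\begin{equation}\label{diag}
\sum_\iota A_\iota^2\cos^2\theta_\iota=\bar R\,\big(1-N^{-1/3}+O(N^{-2/5})\big).
\end{equation}

\emph{Step 2: the correction.} Order the indices. Let $\iota=(Q,j)<\kappa$ belong to cubes whose doubles meet, and let $k=k_\iota\pm k_\kappa$. With $g$ and $c$ evaluated at $\psi_Q$, put
\[
\mathfrak b^\pm_{\iota\kappa}=-\frac{c[k,\xi_\iota,\xi_\kappa]}{2g(k,k)} .
\]
The forms $g$ of neighboring cubes differ by $O(a^5)$, and their $\Lambda_Q$ are comparable. Hence \eqref{cone} and the separation of directions give $|g(k,k)|\gtrsim\Lambda_Q^2\Theta^2$. In particular, $|k|\gtrsim\Lambda_Q\Theta$ and $|\mathfrak b^\pm_{\iota\kappa}|\lec\Lambda_Q^{-1}\Theta^{-2}$. Define
\[
\ph=\sum_{\iota=(Q,j)}\Lambda_Q^{-1}A_\iota\sin\theta_\iota+\sum_{\iota<\kappa,\ \pm}\mathfrak b^\pm_{\iota\kappa}A_\iota A_\kappa\sin(\theta_\iota\pm\theta_\kappa).
\]
Collecting the terms in which the derivative falls on a phase, we have
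\begin{equation}\label{U}
\na\ph=\sum_\iota U_\iota\xi_\iota+O(a^4),\qquad
\sum_\iota|U_\iota-A_\iota\cos\theta_\iota|\lec\frac{N\bar R}{\Theta^2}\lec Na^{\ep/2}\bar R^{1/2}.
\end{equation}
Also $\sum_\iota|A_\iota|\lec(N\bar R)^{1/2}$, so $|\na\ph|\lec N^{1/2}a$. Set
\begin{equation}\label{Mprime}
M'=\sum_Q\chi_Q^2R_Q\,\xi_Q\otimes\xi_Q-\sum_{\iota,\kappa}\big(U_\iota U_\kappa-\mathbf 1_{\iota\ne\kappa}A_\iota A_\kappa\cos\theta_\iota\cos\theta_\kappa\big)\,\xi_\iota\otimes\xi_\kappa .
\end{equation}

\emph{Step 3: the remaining stress.} Fix $z$ with $\bar R>0$; elsewhere $M'=0$. Write \eqref{Mprime} as $M'=\sum\mathfrak m_{\iota\kappa}\,\xi_\iota\otimes\xi_\kappa$ with symmetric coefficients, where the indices now also label the $\xi_Q$. By \eqref{diag}, \eqref{U} and $N^{3/2}a^{\ep/2}\le N^{-2/5}$,
\[
R':=\sum\mathfrak m_{\iota\kappa}\approx N^{-1/3}\bar R,\qquad\sum|\mathfrak m_{\iota\kappa}|\lec\bar R .
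\]
By \eqref{RQ}, all the covectors occurring at $z$ are within $O(\Theta_1)$ of one of them, $\xi$, where $\Theta_1=N\Theta+a^{3-\ep}/|M(z)|$. Put $\eta_\iota=\xi_\iota-\xi$ and $\eta=\sum\mathfrak m_{\iota\kappa}\eta_\kappa/R'$. Then
\[
M'-R'(\xi+\eta)\otimes(\xi+\eta)=\sum\mathfrak m_{\iota\kappa}\,\eta_\iota\otimes\eta_\kappa-R'\eta\otimes\eta=O(N^{1/3}\bar R\Theta_1^2).
\]
Each $\xi_\iota$ is null for $g=g(\psi(z))$ up to $O(a^5)$. Polarization gives $g(\xi_\iota,\xi_\kappa)=O(\Theta_1^2)$, and so $g:M'=O(\bar R\Theta_1^2)$. It follows that $R'g(\xi+\eta,\xi+\eta)=O(N^{1/3}\bar R\Theta_1^2)$. Since $\bar R\lec|M(z)|$ and $a^{3-2\ep}\lec|M(z)|\lec a^2$,
\[
N^{1/3}\bar R\Theta_1^2\lec N^3a^{3-\ep/2}\lec a^{3-\ep}.
\]
The second estimate in \eqref{B2} now follows from \eqref{cone}. The first follows from $|M'|\lec R'+R'|\eta|^2+a^{3-\ep}$ and $R'|\eta|^2\lec N^{1/3}\bar R\Theta_1^2$.

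\emph{Step 4: the flux.} The first sum in \eqref{Mprime} equals $M+O(a^{3-2\ep})$. By Taylor's formula, $\cF(\psi+\na\ph,M')-\cF(\psi,M)$ is equal, up to $O(a^{3-2\ep})$, to
\[
\sum_\iota A_\iota\cos\theta_\iota\,\cF'[\xi_\iota]+\sum_{\iota<\kappa,\ \pm}A_\iota A_\kappa\cos(\theta_\iota\pm\theta_\kappa)\Big(\mathfrak b_{\iota\kappa}^\pm\cF'[k_\iota\pm k_\kappa]+\tfrac12\cF''[\xi_\iota,\xi_\kappa]\Big).
\]
At a cost of $O(a^4)$, we evaluate $\cF'$ and $\cF''$ at $\psi_Q$, where $\iota=(Q,j)$. Each term is then of the form $A(z)\,Y\cos\theta$, with $Y$ and $k=\na\theta$ constant and $|Y|\lec\Theta^{-2}$. In the first sum, $k\cdot Y=0$ by \eqref{dPi}. In the second, the choice of $\mathfrak b^\pm_{\iota\kappa}$ leaves only the entries $\frac12k\cdot Z_\nu(\xi_\iota,\xi_\kappa)$ in $k\cdot Y$, and these are $O(a^5\Lambda_Q)$ by \eqref{ids}. Now
\[
\div\Big(A\sin\theta\,\frac{Y\wedge k}{|k|^2}\Big)=AY\cos\theta+O\Big(\frac{|A|\,|k\cdot Y|+|\na A|\,|Y|}{|k|}\Big),
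\]
and the errors add up to $O(Na^7\Theta^{-3})=O(a^4)$. Let $G$ be the sum of these divergences. This proves \eqref{B1}. Finally, the amplitudes in $\na\ph$, $G$ and $M'$ have bounded sum, and each derivative costs $O(\Lambda_Q)$. This proves \eqref{B3}.
\end{proof}

\begin{prop}\label{p.B}
There are smooth $\ph^{(2)}$ and $G^{(2)}$, supported in $\{r\le h/a\}$, with $\div G^{(2)}=0$ and
\begin{gather*}
\cF\Big(\td\psi+\na\ph^{(1)},\sum_iM_i\Big)+G^{(2)}=\cF(\td\psi+\na\ph^{(1)}+\na\ph^{(2)})+O(a^{3-2\ep}),\\
|\na\ph^{(2)}|\lec a^{1-\ep},\qquad|\na^k(\na\ph^{(2)},G^{(2)})|\lec(a^{C_1}h)^{-k}\quad(k\ge0).
\end{gather*}
\end{prop}

\begin{proof}
By Proposition \ref{p.A}, each $M_i$ satisfies the hypotheses of Lemma \ref{lem.B} with $\psi=\td\psi+\na\ph^{(1)}$ and $h'=h$. One application changes $\psi$ by at most $a^{1-\ep}$. For any stress of size $O(a^2)$, this changes its flux and its distance to $\cN_\psi$ by $O(a^{3-\ep})$. Hence the new stress and the untouched ones satisfy the hypotheses again, with $a^{10}h'$ in place of $h'$.

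Apply the lemma $\lceil60/\ep\rceil$ times to each $M_i$ in turn. By \eqref{B2}, the final stresses are $O(a^{3-\ep})$, and we absorb them into the error. There are $C_1/10$ applications in all, a number independent of $a$. All corrections are supported where some $|M_i|\ge\frac12a^{3-2\ep}$. This set lies in $\{r\le h/a\}$ by Proposition \ref{p.A}(ii).
\end{proof}

\section{Definition of the new error and the new scale}

Let $\chi(t)$ be supported in $[-a,T+a]$ and equal to $1$ on $[-a/2,T+a/2]$, with $|\chi^{(k)}|\lec a^{-k}$. Define
\[
\psi_{q+1}=\psi^*+\na\ph^{(1)}+\na\ph^{(2)},\qquad E_{q+1}=\chi\,\big(F^*+G^{(1)}+G^{(2)}-\cF(\psi_{q+1})\big).
\]
By \eqref{Fstar}, this is a relaxed flow on $I_{q+1}$. From \eqref{reg1}, \eqref{reg2} and Propositions \ref{p.A} and \ref{p.B},
\begin{equation}\label{sup}
\norm{E_{q+1}}_0\lec a^{3-2\ep},\qquad\norm{\psi_{q+1}-\psi_q}_0\lec a^{1-\ep}.
\end{equation}
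Set
\[
\hat\ell=c_0\max\big(r-h/a,\ a^{C_1}h\big),\qquad\ell_{q+1}=a^\ep\hat\ell ,
\]
where the fixed constant $c_0>0$ is small enough that $\hat\ell$ is a scale. We have $\hat\ell\le\ell_q\le a$ and $\hat\ell\lec r+h$ everywhere, and $\hat\ell=c_0a^{C_1}h$ on the supports of $\ph^{(2)}$ and $G^{(2)}$. The derivative bounds of Section \ref{ss.lin} and of Propositions \ref{p.A} and \ref{p.B} therefore give
\begin{equation}\label{crude}
\norm{E_{q+1}}_{\hat\ell}+\norm{\psi_{q+1}-\psi_q}_{\hat\ell}\lec1 .
\end{equation}

\section{Proofs of the key inductive propositions}

\subsection{Proof of Proposition \ref{p.ind}}
For small $a_0$ we have $a^{C_1+C_2+2}\ell_q\le\ell_{q+1}\le a\ell_q$. Since $(b-1)C_3\ge C_1+C_2+2$ and $b<2$, the pointwise bounds in \eqref{ind2} hold at level $q+1$.

For the integral bound, fix $t$. Where $r\ge2h/a$ we have $\hat\ell\gtrsim r$. Summing Proposition \ref{p.A}(iv) over dyadic values of $\tau$, and using $s<1$, gives $\int r^{-s}dx\lec\la^s\int\td\ell^{-s}dx$. On the remaining set we use (iv) with $\tau=2\sigma/a$:
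\[
\int_{\{r\le2h/a\}}\hat\ell^{-s}dx\lec\Big(\frac\la{a^{C_1}\sigma}\Big)^s\,\frac\sigma a\,|\log\sigma|\int\td\ell^{-s}dx\lec\la^s\int\td\ell^{-s}dx ,
\]
because $\sigma^{1-s}\le a^{C_1+2}$. Consequently
\[
\int\ell_{q+1}^{-s}dx\lec a^{-(1+3\ep)s}\int\ell_q^{-s}dx\le a^{-s-3\ep}\,a^{-1-s}.
\]
Since $(b-1)(1+s)\ge s+14\ep$, this proves \eqref{ind2} at level $q+1$.

By the choice of $\gamma$, $(\inf\ell_{q+1})^{-\gamma}\le a^{-\ep/2}$. Lemma \ref{lem.int}, \eqref{sup}, \eqref{crude} and $a^{\ep K}\le a^5$ now yield
\[
\tn{E_{q+1}}_{\ell_{q+1}}\lec a^{3-5\ep/2},\qquad\tn{\psi_{q+1}-\psi_q}_{\ell_{q+1}}\lec a^{1-3\ep/2}.
\]
As $b(2+\ep)\le3-9\ep/2$, the first estimate gives the bound on $E_{q+1}$ in \eqref{ind1}. The second gives \eqref{cauchy}. The bound on $\psi_{q+1}-\bar\psi$ follows from \eqref{cauchy}, since $\ell_{q+1}\le\ell_q$ and $a^{1-2\ep}\le a_q^{1/2}-a_{q+1}^{1/2}$. \qed

\subsection{Proof of Proposition \ref{p.bif}}
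Since $\cR$ is causal, the iterates that solve \eqref{fix} for the two tuples coincide for $t\le t_1$. So do the solutions. After this step the construction consists of boundedly many operations, each of which uses its input only within distance $O(\sup\td\ell)=O(a^{1+\ep})$, apart from the successive choice of the integers $j_Q$. In each operation we copy all choices made for the first tuple, including the $j_Q$, on the cubes that lie in the earlier region where the inputs agree. We then make the remaining choices. This is allowed because any admissible partial choice of the $j_Q$ can be extended. The resulting successor coincides with the fixed one for $t\le t_1-a$.

For the other successor, select a cube $Q$ of the tiling of $\td\ell$ that meets $\{t=7T/8\}$, and replace $\Phi_1$ by $\Phi_1+1/(2\la)$ in this cube. This affects none of the estimates, and the preceding paragraph still applies. By \eqref{meas}, there is $z\in\frac12Q$ with $r_Q(z)\gtrsim1$. At this point $\Sigma(z)=\frac12\Z$ and $\mathsf s=\operatorname{sgn}\sin2\pi\theta$. By \eqref{theta}, the replacement changes $\theta_1$ by $\frac12+O(a)$ and the other $\theta_j$ by $O(a)$. Hence $r_Q(z)\gtrsim1$ for both successors, and both layer corrections vanish near $z$. By \eqref{grad} and Lemma \ref{lem.prof}(c),
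\[
|\psi_{q+1}^+(z)-\psi_{q+1}^-(z)|=2a\sqrt{\mathsf e_1}\,|\xi_1|+O(a\delta)\ge a^{1+\ep}.
\]
This completes the proof. \qed

\appendix
\section{Some technical lemmas}

\begin{lem}\label{lem.int}
For every scale $\ell$ and $0<\tau\le1$,
\[
\norm F_{\tau\ell}\lec\norm F_0+\tau^K\norm F_\ell,\qquad[F]_\gamma\lec(\inf\ell)^{-\gamma}\norm F_\ell .
\]
\end{lem}
\begin{proof}
The first estimate is a rescaling of $\norm F_{C^{K,\gamma}(B_1)}\lec\norm F_{C^0(B_1)}+[\na^KF]_{\gamma,B_1}$. For the second, use the gradient bound when $|z-z'|\le\ell(z)$ and the supremum bound otherwise.
\end{proof}

\begin{lem}\label{lem.CZ}
Let $\mathsf K$ be a distribution on $\R^{1+d}$ that is homogeneous of degree $-1-d$ and smooth away from the origin. Let $H$ be supported in a ball of radius $r_0$, and let $\ell\le r_0$ be a scale, lifted to $\R^{1+d}$. Then $\norm{\mathsf K*H}_*\le C\norm H_*$, where $\norm\cdot_*=\norm\cdot_\ell+r_0^\gamma[\,\cdot\,]_\gamma$ and $C$ is independent of $r_0$ and $\ell$.
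\end{lem}
\begin{proof}
The distribution $\mathsf K$ is a principal value kernel plus a multiple of the Dirac mass. The classical Schauder estimate gives $\norm{\mathsf K*H}_0+r_0^\gamma[\mathsf K*H]_\gamma\lec r_0^\gamma[H]_\gamma$. Fix $z$, and write $H=H_1+H_2$ using a smooth cutoff, with $H_1$ supported in $B(z,3\ell(z))$ and $H_2=0$ on $B(z,2\ell(z))$. The Schauder estimate at scale $\ell(z)$, applied to the derivatives of $H_1$, bounds the contribution of $H_1$ by $C\norm H_\ell$. On $B(z,\ell(z))$ and for $k\ge1$,
\[
|\na^k\mathsf K*H_2|\lec\norm H_0\int_{|y|\ge\ell(z)}|y|^{-1-d-k}\,dy\lec\ell(z)^{-k}\norm H_0 .\qedhere
\]
\end{proof}

\begin{lem}\label{lem.ker}
For every $l\ge1$ there are locally integrable $A_1,A_2$ on $\R^{1+d}$, homogeneous of degree $2l-1-d$, smooth away from the origin and supported in $\{|x|\le t\}$, such that $\pa_t^{2l}A_1+\Delta_x^lA_2$ is the Dirac mass at the origin.
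\end{lem}
\begin{proof}
By combining dilates of a mollifier, choose a radial $\eta\in C_c^\infty(B_1)$ on $\R^d$ with $\hat\eta(k)=1+O(|k|^{2l})$. Set $A_1=\mathbf 1_{t>0}\,t^{2l-1-d}\eta(x/t)/(2l-1)!$. Its Fourier transform in $x$ is $\mathbf 1_{t>0}\,t^{2l-1}\hat\eta(tk)/(2l-1)!$. Hence
\[
\pa_t^{2l}\hat A_1=\delta_0(t)+\mathbf 1_{t>0}\,t^{-1}\hat\eta_1(tk),
\]
where $\eta_1\in C_c^\infty(B_1)$ is radial and $\hat\eta_1=O(|k|^{2l})$. A radial function in $C_c^\infty(B_1)$ with zero integral is the Laplacian of a radial function in $C_c^\infty(B_1)$. Using this $l$ times gives $\eta_1=-\Delta^l\eta_2$. Take $A_2=\mathbf 1_{t>0}\,t^{2l-1-d}\eta_2(x/t)$.
\end{proof}

\begin{lem}\label{lem.sign}
For every large $N$ there are $\varsigma_1,\dots,\varsigma_N\in\{\pm1\}$ with
\[
\sup_{y\in\R^2}\Big|\sum_{j=1}^N\varsigma_je^{i(jy_1+j^2y_2)}\Big|\le2N^{3/5}.
\]
\end{lem}
\begin{proof}
Choose independent random signs. By Hoeffding's inequality, the modulus at a given $y$ exceeds $N^{3/5}$ with probability at most $4\exp(-N^{1/5}/4)$. Some choice of signs therefore gives modulus at most $N^{3/5}$ on a grid of spacing $N^{-3}$ in $[0,2\pi]^2$. The gradient of the sum is at most $2N^3$, and the claim follows.
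\end{proof}

\end{document}
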